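\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\def\R{\mathbb R}\def\p{\partial}\def\ve{\varepsilon}\def\les{\lesssim}
\def\Lb{\underline L}\def\e{\mathbf e}\def\eb{\bar{\mathbf e}}
\def\jt{\langle t\rangle}\def\js{\langle s\rangle}\def\wb{\widetilde\square}
\def\si{\sigma}\def\ka{\kappa}\def\ga{\gamma}\def\dl{\delta}
\def\E{\mathcal E}\def\cP{\mathcal P}\def\cA{\mathcal A}\def\B{\mathcal B}
\def\J{\mathcal J}\def\cS{\mathcal S}\def\T{\mathbb T}
\def\LL{\mathbb L}\def\GG{\mathbb G}\def\fg{\mathfrak g}
\def\sa{\mathsf a}\def\sB{\mathsf b}\def\sC{\mathsf c}\def\sm{\mathsf m}
\def\sd{\mathsf d}\def\sdb{\bar{\mathsf d}}\def\sn{\mathsf n}
\def\sL{\mathsf l}\def\sS{\mathsf s}
\newcommand{\head}[1]{\vskip 0.5cm\centerline{\bf #1}\vskip 0.3cm}
\newcommand{\st}[1]{\vskip 0.2cm\noindent{\bf #1}}
\begin{document}
\title{Global smooth solutions of the Einstein--Yang--Mills equations with large Yang--Mills data}
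\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\vskip 0.3cm

We study the Einstein--Yang--Mills equations on $\R^{1+3}$ with an arbitrary compact gauge group and gravitational coupling $\lambda$. When $\lambda=0$ and the metric is flat, Eardley and Moncrief proved that smooth data of any size give global solutions. We show that large solutions remain global when they are weakly coupled to gravity. Let $(A^*,E^*)$ be smooth Yang--Mills data on Euclidean space which agree with a Coulomb field outside some ball. Neither the field nor its charge is assumed to be small, and no symmetry is imposed. If $\lambda$ is small, then every asymptotically flat data set close to these data has a causally geodesically complete development, in which the metric tends to the Minkowski metric and the Yang--Mills curvature decays. The proof carries the product weights and the approximate characteristics of Ding, Liu and Yin over to a gauge covariant first order system.

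\head{\S 1. Introduction and main results}

Let $G$ be a compact Lie group whose Lie algebra $\mathfrak k$ carries an invariant inner product. Consider the Einstein--Yang--Mills equations
\begin{equation}
\left\{\begin{aligned}
&R_{\mu\nu}=\lambda\big(\langle F_{\mu\alpha},F_\nu{}^\alpha\rangle-\tfrac14g_{\mu\nu}\langle F_{\alpha\beta},F^{\alpha\beta}\rangle\big),\\
&d_A*_gF=0
\end{aligned}\right.\tag{1.1}
\end{equation}
for a Lorentzian metric $g$ and a $\mathfrak k$-valued one-form $A$ on $\R^{1+3}$. Here $F=dA+\frac12[A\wedge A]$, $d_A=d+[A\wedge\cdot\,]$, and $\lambda\ge0$ is the gravitational coupling. A data set on $\R^3$ consists of the induced metric $\bar g$, the second fundamental form $\bar k$, the spatial connection $\bar A$ and the electric field $E_i=F(\mathbf n,\p_i)$, where $\mathbf n$ is the future unit normal. Data sets are always assumed to be smooth and to satisfy the constraints. We denote the Minkowski metric by $m$.

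If $F=0$, then $m$ is globally stable by [8] and [19]. If $G$ is abelian and the data are small, the same is true by [4] and [24]; see [16] for a charged scalar field.

If $\lambda=0$ and $g=m$, then smooth data of any size give global smooth solutions by [12]. This was extended to fixed globally hyperbolic backgrounds in [9]. The decay of large flat solutions without charge is proved in [7] and [25].

If $\lambda>0$ and $G$ is not abelian, small hyperboloidal data are treated in [13], and stability in the exterior of an outgoing cone is proved in [14] and [22]. These theorems concern regions in which $F$ is small. Large fields need not disperse, since for $G=SU(2)$ there are smooth static asymptotically flat solutions ([3], [23]).

It remains to decide whether the large solutions of [12] stay global when $\lambda$ is small but positive. To our knowledge, no global result without symmetry is available in this case. We settle the question for the following class of large data. Let $(A^*,E^*)$ be smooth on $\R^3$ and satisfy, for some $R_0\ge1$ and some $Q^*\in\mathfrak k$,
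\begin{equation}
\p_iE^*_i+[A^*_i,E^*_i]=0\ \text{ on }\R^3,\qquad A^*=0,\quad E^*=Q^*x/r^3\ \text{ for }r=|x|\ge R_0.\tag{1.2}
\end{equation}
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. We consider data sets of the form
\begin{equation}
\bar g_{ij}=\Big(1+\frac{2M\chi(r)}r\Big)\dl_{ij}+\bar g^1_{ij},\quad \bar A=A^*+A^1,\quad E=E^*+(Q-Q^*)\frac{\chi(r)x}{r^3}+E^1,\tag{1.3}
\end{equation}
with $M\in\R$ and $Q\in\mathfrak k$, and we put $\|f\|_{s,a}=\sum_{j\le s}\|(1+r)^{a+j}\nabla^jf\|_{L^2}$. Our main result is the following.

\st{Theorem 1.1.} {\it Let $0<\ga\le\frac14$, $N\ge15$ and $\dl=5^{-N}\ga^2/20$, and let $(A^*,E^*)$ satisfy (1.2). There are $\ve_0>0$ and $C>0$ with the following property. If $0<\ve\le\ve_0$ and a data set of the form (1.3) satisfies
\begin{equation}
\lambda+|M|+|Q-Q^*|+\|(\bar g^1,A^1)\|_{N+2,\ga-\frac12}+\|(\bar k,E^1)\|_{N+1,\ga+\frac12}\le\ve^2,\tag{1.4}
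\end{equation}
then (1.1) has a smooth, causally geodesically complete solution on $\R^{1+3}$ with these data. In wave coordinates and for $t\ge0$, with $\tau=1+t+r$ and $\si=1+|r-t|$,
\begin{equation}
|g-m|\le C\ve\tau^{-1+2\dl},\qquad |F|\le C\min\big\{\tau^{-1},\ \tau^{-1+\dl}\si^{-1-\ga/2}+\tau^{-2}\big\}.\tag{1.5}
\end{equation}}

\st{Remark 1.1.} {\it The field $(A^*,E^*)$ and the charge $Q^*$ are arbitrarily large. If $(g,A)$ solves (1.1) with coupling $\lambda>0$, then $(\lambda^{-1}g,A)$ solves it with coupling $1$. Hence Theorem 1.1 also describes, for a fixed Newton constant, strong Yang--Mills fields spread over a large region. The static solutions of [3] show that some restriction relating $\lambda$ to the data is needed.}

\st{Remark 1.2.} {\it Data satisfying (1.4) are supplied by the conformal method. Let $B^*$ be the magnetic field of $A^*$, and suppose that the compactly supported momentum density $\langle E^*\times B^*\rangle$ has integral zero. Take $\bar g_{ij}=u^4\dl_{ij}$, $\bar k=u^{-2}\varsigma$, $\bar A=A^*$ and $E=u^{-2}E^*$. The momentum constraint has a trace free solution $\varsigma=O(\lambda r^{-3})$. The equation $-8\Delta u=|\varsigma|^2u^{-7}+\lambda(|E^*|^2+|B^*|^2)u^{-3}$ is solved by contraction for small $\lambda$. Then (1.4) holds with $\ve^2=C\lambda$.}

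\st{Remark 1.3.} {\it We do not treat every flat solution of finite weighted norm. The last two conditions in (1.2) serve to prove the bounds of Lemma 6.1 for the flat solution. Any part of the tail which is not of Coulomb type has to be small, as in (1.4).}

\vskip 0.2cm
Let us describe the proof. Ding, Liu and Yin [10] treat a scalar wave equation which contains both a long range metric term and a null form. Building on [1], [2] and [17], they use an energy weight which is a product of factors, one for each kind of term. They recover sharp decay from slowly growing energies by integrating along an approximate characteristic field. We follow this plan, since (1.1) has the same two features: the metric is long range, and the gauge covariant commutators are null forms. The characteristic field of [10] appears in Proposition 3.2. Alinhac's ghost factor $e^{\varphi(q)}$ multiplies both $\p_t$ and the fractional Morawetz field of [20]. A further factor, introduced in Proposition 4.3, absorbs the large charge. The eikonal factor in the weight of [10] is not needed, because the wave gauge controls the relevant component of the metric.

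Two more points are essential. First, we write the Yang--Mills equations as $d_AW=0$ with $W=F+i*_gF$, and we view the $g$-self-dual forms as a graph over the $m$-self-dual ones, as in [11]. The metric then enters the flat Morawetz estimate only through tangential derivatives in the components with large weights. Second, every Yang--Mills commutator either gains a power of $t$ or is controlled by energies of lower order. So the growth exponents improve without any smallness of $F$, and Cauchy stability covers the remaining bounded time interval. A reduction to late times is also used for large solutions of the Einstein--scalar field equations in [21]. The treatment of the Einstein part follows [19], with Lie derivatives as in [18], and the subtraction of a Coulomb field follows [20].

In \S2 we derive the commuted equations. In \S3 we prove sharp decay under a bootstrap assumption. The weighted energy inequalities are established in \S4 and applied to the higher order energies in \S5. The proof of Theorem 1.1 is completed in \S6.

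\vskip 0.2cm
The following notation is used throughout. We write $\omega=x/r$, $q=r-t$, $q_+=\max(q,0)$, $\jt=1+t$ and $\ka=\si/\tau\le1$. We set
$$p=\tfrac12+\ga,\quad\rho=\tfrac12+\tfrac\ga4,\quad\dl_k=5^{k+1}\dl,\quad\dl'=\dl_{N-1}=\tfrac{\ga^2}{20},\quad\eta=\tfrac\dl{2N+2},\quad n=N-7,$$
$$\varphi(q)=\int_{-\infty}^q(1+|s|)^{-2\rho}ds,\qquad w=e^{\varphi(q)}(1+q_+)^p.$$
Then $w\les\si^p$ and $w\si^{-2\rho}\le w'\les w\si^{-1}$. The symbol $\|\cdot\|$ is the norm of $L^2(\R^3)$, and $\|\cdot\|_{2,2}$ is the norm of $L^2([0,t]\times\R^3)$. Sources are measured in the norms
$$\|f\|_{\LL}=\int_0^t\|f\|\,ds,\qquad\|f\|_{\GG}=\inf\big\{\|f_1\|_{\LL}+\|\si^\rho f_2\|_{2,2}:\ |f|\le f_1+f_2\big\}.$$
Implicit constants may depend on $G$, $\ga$, $N$, $(A^*,E^*)$ and the constant $\Lambda$ in (3.1). They never depend on $\ve$ or on time, and $\ve$ is small in terms of them.

\head{\S 2. Preliminaries}

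Let $L=\p_t+\p_r$ and $\Lb=\p_t-\p_r$. Let $e_1,e_2$ be a local orthonormal frame on the spheres, independent of $t$ and $r$, and put $\e=(e_1+ie_2)/\sqrt2$. Unless $g$ is specified, indices are moved with $m$, so that $L_\mu=\p_\mu q$. With $\bar\p$ standing for $L,e_1,e_2$, we have
\begin{equation}
\p_\mu=-\tfrac12L_\mu\Lb+O(\bar\p).\tag{2.1}
\end{equation}
For a symmetric tensor $H$, we put $|H|_{LL}=|H^{\mu\nu}L_\mu L_\nu|$, and we denote by $\Pi H$ its restriction to the span of $e_1,e_2$. For a two-form $V$ and a three-form $f$, we put
$$|V|_0^2=\sum_a|V(L,e_a)|^2,\quad|V|_1^2=|V|_0^2+|V(L,\Lb)|^2+|V(e_1,e_2)|^2,\quad|f|_\flat^2=\sum_a|f(L,\Lb,e_a)|^2.$$
Thus $V=dq\wedge\xi+O(|V|_1)$ with $\xi$ tangent to the spheres.

The derivative $D=\p+[A,\cdot\,]$ acts on Cartesian components, and $\bar D$ stands for $D_L,D_{e_1},D_{e_2}$. On tensors which are not $\mathfrak k$-valued the bracket is omitted. Let $Z$ be one of the fields $\p_\mu$, $\Gamma_{ij}=x_i\p_j-x_j\p_i$, $\Gamma_{0i}=t\p_i+x_i\p_t$ and $S=x^\mu\p_\mu$. Define $\hat S=D_S$, and $\hat Z=\mathcal L_Z+[A(Z),\cdot\,]$ for $Z\ne S$. We write $V_I=\hat Z^IV$ for a string $I$ of length $|I|$. The operators $\hat Z$ obey the Leibniz rule for brackets, inner products and contractions with $m$, and they commute with $*_m$.

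\st{Lemma 2.1.} {\it For $l=0,1$,
\begin{equation}
\si|DV|+\tau|\bar DV|\les\sum_{|I|\le1}|V_I|,\qquad\si|D_LV|_l+\si|D_{\Lb}V|_l\les\sum_{|I|\le1}|V_I|_l.\tag{2.2}
\end{equation}
Given $(t,x)$, let $\mathcal O=\{x':||x'|-r|\le\si/10\}$ if $r\ge\jt/4$, and $\mathcal O=\{|x'|\le\jt/2\}$ otherwise. Then
\begin{equation}
\tau\si^{1/2}|V(t,x)|\les\sum_{|I|\le3}\|V_I\|_{L^2(\mathcal O)},\tag{2.3}
\end{equation}
and for $r\ge\jt/4$ one may use $|\cdot|_l$ on both sides. Finally, when the left side is finite,
\begin{equation}
\|w\si^{-1}\phi\|\les\|w\p_r\phi\|.\tag{2.4}
\end{equation}}

\noindent{\bf Proof.} We have $(t\pm r)(\p_t\pm\p_r)=S\pm\omega^i\Gamma_{0i}$, and the angular derivatives are expressed by $r^{-1}\Gamma_{ij}$ or by $t^{-1}\Gamma_{0i}$. The zeroth order part of $\omega^i\hat\Gamma_{0i}$ is the boost in the direction $\omega$, which is diagonal in the null frame. This gives (2.2).

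The seminorms are invariant under rotations and gauge transformations. Hence $\big|\Gamma_{ij}|V|_l\big|\le|\hat\Gamma_{ij}V|_l$ and $\big|\p_r|V|_l\big|\le|D_rV|_l$, and likewise for $|V|$. On the shell we apply $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$ on $\mathbb S^2$, followed by the Sobolev inequality in $r$ at the scale $\si$. On the ball we apply $W^{1,2}\subset L^6$ and $W^{1,6}\subset L^\infty$ at the scale $\tau$. This proves (2.3).

Let $y(q)=\si^{2\ga}$ for $q\ge0$ and $y(q)=\si^{-1}$ for $q<0$. Then $y'\sim w^2\si^{-2}$ and $y\les w^2\si^{-1}$. Now (2.4) follows from $\int y'\phi^2r^2dr\le-2\int y\phi\,\p_r\phi\,r^2dr$. \hfill$\square$

\vskip 0.2cm
Note that $\mathcal O$ has volume comparable to $\tau^2\si$, and that $\tau,\si,w$ vary on $\mathcal O$ by bounded factors.

We use the temporal gauge $A_0=0$ and wave coordinates, that is, $\p_\mu\fg^{\mu\nu}=0$ for $\fg^{\mu\nu}=|\det g|^{1/2}g^{\mu\nu}$. At $t=0$ we take $g_{00}=-1+2M\chi(r)/r$ and $g_{0i}=0$. We normalize the perturbation by $\fg=m+\ve H$. The Einstein equations become (see [5, \S2])
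\begin{equation}
\wb H\equiv\fg^{\mu\nu}\p_\mu\p_\nu H=\ve\,\mathcal N(\ve H)(\p H,\p H)+\ve\,\mathcal T(\ve H)(F,F).\tag{2.5}
\end{equation}
Here $\mathcal N$ and $\mathcal T$ are quadratic forms depending smoothly on $\ve H$. The form $\mathcal N(0)$ is a linear combination of contractions with $m$. The form $\mathcal T(0)$ is the flat stress tensor multiplied by $2\lambda\ve^{-2}\le2$. Since $\p_\mu H_I^{\mu\nu}=0$, (2.1) gives
\begin{equation}
|L_\mu\Lb H_I^{\mu\nu}|+|\p H_I|_{LL}\les|\bar\p H_I|.\tag{2.6}
\end{equation}
We split $H=H^0+h$, where $H^0=-4M\ve^{-1}r^{-1}\chi(r/\jt)\,\p_t\otimes\p_t$. Then
\begin{equation}
|\p^jH^0_I|\les\tau^{-1-j},\qquad\square H^0_I=0\ \text{ and }\ \p_\mu(H^0_I)^{\mu\nu}=0\quad\text{for }r\ge\jt/2.\tag{2.7}
\end{equation}

Let $\cS^\pm$ be the spaces of complex two-forms with $*_mV=\mp iV$, and write $V=V^++V^-$ accordingly. We orient $e_1,e_2$ so that
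\begin{equation}
V(L,\eb)=V(\Lb,\e)=0,\qquad|V(L,\Lb)|=2|V(\e,\eb)|\qquad\text{for }V\in\cS^+.\tag{2.8}
\end{equation}
For $\cS^-$ the roles of $\e$ and $\eb$ are exchanged.

\st{Lemma 2.2.} {\it For small $|\ve H|$, the forms with $*_gV=-iV$ are exactly the forms $U+\B U$ with $U\in\cS^+$. Here $\B:\cS^+\to\cS^-$ is a smooth function of $\ve H$, and $\B=\ve\B^{\rm lin}(H)+O(|\ve H|^2)$. The linear part is Lorentz equivariant, and
\begin{equation}
(\B^{\rm lin}(H)U)(L,\eb)=\tfrac14H_{LL}\,U(\Lb,\eb)+O(|H||U|_1).\tag{2.9}
\end{equation}}

\noindent{\bf Proof.} We have $*_gV=*_m(V+\mathcal KV)$, where $(V+\mathcal KV)^{\mu\nu}=|\det\fg|^{-1/2}\fg^{\mu\alpha}\fg^{\nu\beta}V_{\alpha\beta}$. The $\cS^-$ part of the equation $*_gV=-iV$ is $2V^-=-(\mathcal KV)^-$. This determines $V^-=\B V^+$, and the graph of $\B$ has the dimension of the eigenspace. The linear part of $\mathcal K$ is $\ve$ times
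$$V\mapsto V(H\cdot,\cdot)+V(\cdot,H\cdot)-\tfrac12({\rm tr}H)V.$$
The trace term preserves $\cS^+$, and $HL=-\frac12H_{LL}\Lb$ modulo $L,e_1,e_2$. Evaluating on $(L,\eb)$ gives (2.9). \hfill$\square$

\vskip 0.2cm
Set $W=F+i*_gF$. By (1.1) and the Bianchi identity, $d_AW=0$, and Lemma 2.2 gives $W^-=\B W^+$. Let $\Omega=(1+i*_m)(r^{-2}dt\wedge dr)$, a closed form in $\cS^+$. We subtract the Coulomb field after commuting:
\begin{equation}
W_I^0=\chi(q)Q\,\Omega_I,\qquad U_I=W_I^+-W_I^0,\qquad W_I^1=W_I-W_I^0=U_I+W_I^-.\tag{2.10}
\end{equation}
Thus $W_I^0$, $W_I^1$ and $U_I$ are defined by (2.10), and not by differentiating the corresponding fields of order zero. We claim that
\begin{equation}
|W_I^0|\les\tau^{-2},\qquad|W_I^0|_0\les\ka\tau^{-2}.\tag{2.11}
\end{equation}
If $I$ contains a translation, then $\Omega_I$ is homogeneous of degree at most $-3$, and the claim is clear. Otherwise $\Omega_I$ is homogeneous of degree $-2$. In this case $|\Omega_I|_0=0$ on the cone $q=0$, because this property of $\Omega$ is preserved by Lorentz transformations and dilations. The mean value theorem then gives (2.11). With $\Theta=[A,Q]$, we also have
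\begin{equation}
d_AW_I^0=\chi'(q)\,dq\wedge Q\Omega_I+\chi(q)\,\Theta\wedge\Omega_I,\qquad|DW_I^0|\les\tau^{-2}(\si^{-1}+\chi(q)|\Theta|).\tag{2.12}
\end{equation}

To state the commuted equations, we introduce
$$\sd_J=|\p H_J|+\si^{-1}|H_J|+|W_J^+|,\qquad\sdb_J=|\bar\p H_J|+|W_J^+|_1+\ka\sd_J,\qquad\sS_J=|\Pi\p H_J|+|W_J^+|,$$
$$\sn_k={\sum}'\sdb_J\sd_K+\si{\sum}'\sd_{J_1}\sd_{J_2}\sd_{J_3},\qquad\sL_k={\sum}'\si^{-1}|H_J|_{LL}\big(|\p H_K|+|W_K^+|\big).$$
A primed sum runs over strings of length at most $k$ whose total length is at most $k+1$. In each such product with $k\le N$, all factors except possibly one have order at most $n$.

\st{Lemma 2.3.} {\it Assume $|H_J|\les1$ for $|J|\le N-3$. Let $k=|I|\le N$ and $R_I=W_I^--\B W_I^+$. With unprimed sums over $|J|+|K|\le k$, we have
\begin{align}
&|\wb H_I|\les\ve\Big(\sn_k+\sL_k+\sum\sS_J\sS_K\Big),\qquad|\Pi\wb H_I|\les\ve\Big(\sn_k+\sum_{|K|<k}|H_J|_{LL}|\Pi\Lb^2H_K|\Big),\tag{2.13}\\
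&|W_I^-|\les\ve\sum|H_J||W_K^+|,\qquad|W_I^-|_0\les\ve\Big(\si\sn_k+\sum|H_J|_{LL}|W_K^+|\Big),\tag{2.14}\\
&|d_AR_I|\les\ve\Big(\sn_k+{\sum}'\sd_J\sd_K\Big),\qquad|d_AR_I|_\flat\les\ve(\sn_k+\sL_k).\tag{2.15}
\end{align}}

\noindent{\bf Proof.} By (2.5), $\ve^{-1}\wb H_I$ is a linear combination of the terms
$$H_J^{\mu\nu}\p_\mu\p_\nu H_K\ \ (|K|<k),\qquad\mathcal N(0)(\p H_J,\p H_K),\qquad\mathcal T(0)(F_J,F_K),$$
and of terms with three or more factors. The latter are bounded by the triple products in $\sn_k$. By (2.1) and (2.2), the first term equals $\frac14(H_J)_{LL}\Lb^2H_K+O(\sn_k)$, and it is $O(\sL_k+\sn_k)$.

Up to $O(\sn_k)$, the second term is a combination of contractions of $L\otimes\Lb H_J\otimes L\otimes\Lb H_K$. By $m(L,L)=0$ and (2.6), such a contraction is $O(\sn_k)$ unless the two vectors $L$ carry the free indices. In that case $\Pi$ annihilates it. Its coefficient is the inner product of $\Lb H_J$ and $\Lb H_K$, or the product of their traces. By (2.6) again, this is $O(\sS_J\sS_K+\sn_k)$.

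In the third term, $F_J={\rm Re}\,W_J$, and the parts $W_J^-$ produce triple products. For two forms of the type $dq\wedge\xi$, the polarized stress tensor is a multiple of $L\otimes L$. This proves (2.13).

Next, $W_I^-$ is a linear combination of the terms $\B_JW_K^+$, and $R_I$ consists of those with $|K|<k$. Moreover, $\B_J$ is $\ve\B^{\rm lin}(H_J)$ plus terms with at least two factors $H$. So (2.14) follows from (2.9), and the first bound in (2.15) follows from (2.2). Finally, $|d_AR_I|_\flat\les|D_{\Lb}R_I|_0+|\bar DR_I|$. The last term is $O(\ve\sn_k)$ by (2.2). By (2.9), $|D_{\Lb}(\B^{\rm lin}(H_J)W_K^+)|_0$ is bounded by a multiple of
$$|\Lb H_J|_{LL}|W_K^+|+|\p H_J||W_K^+|_1+|H_J|_{LL}|D_{\Lb}W_K^+|+|H_J||D_{\Lb}W_K^+|_1.$$
This is $O(\sn_k+\sL_k)$ by (2.6) and (2.2). \hfill$\square$

\vskip 0.2cm
We close the section with the null structure of the commutators. For a two-form $Y$, put
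$$\sC=|Y^+|+|Y^-|,\qquad\sB=|Y^+|_1+\ka|Y^+|+|Y^-|,\qquad\sa=|Y^+|_0+\ka\sB,\qquad\sm=|Y^-|_0.$$
Then $\sa+\sm+\ka\sC\les\sB\les\sC$.

\st{Lemma 2.4.} {\it The form $\J_I=d_AW_I$ is a linear combination of terms $[\iota_Z{\rm Re}\,W_J\wedge W_K]$ with $|J|+|K|\le|I|-1$. For any two-forms $Y_1,Y_2$, the form $f=[\iota_Z{\rm Re}\,Y_1\wedge Y_2]$ satisfies
\begin{equation}
\begin{aligned}
&|f(L,\Lb,\e)|\les\tau(\sa\sC+\sB\sB),&&|f(L,\e,\eb)|\les\tau(\sa\sB+\sm\sB),\\
&|f|_\flat\les\tau(\sa\sC+\sm\sC+\sB\sB),\qquad&&|f|\les\tau\,\sB\sC.
\end{aligned}\tag{2.16}
\end{equation}
In each monomial one factor is evaluated on $Y_1$ and the other on $Y_2$, in both possible ways.}

\noindent{\bf Proof.} On forms, $\hat Z$ differs from $\iota_Zd_A+d_A\iota_Z$ by a constant. Since $d_A^2=[F\wedge\cdot\,]$, we get
$$d_A\hat ZV=(\hat Z+c_Z)d_AV-[\iota_ZF\wedge V]$$
with a constant $c_Z$. The fields $Z$ span a Lie algebra, so the first assertion follows by induction from $d_AW=0$.

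The $\Lb$ component of $Z$ is $O(\si)$, and its other components are $O(\tau)$. Hence $\xi=\iota_Z{\rm Re}\,Y_1$ satisfies
$$|\xi(L)|\les\tau(\sa+\sm),\qquad|\xi(e_a)|\les\tau\sB,\qquad|\xi(\Lb)|\les\tau\sC.$$
By (2.8), $|Y_2(L,\e)|\les\sa$, $|Y_2(L,\eb)|\les\sm$ and $|Y_2(\Lb,\e)|\les|Y_2^-|\le\sB$. The components $Y_2(L,\Lb)$ and $Y_2(\e,\eb)$ are $O(\sB)$. Expanding the wedge product gives (2.16). \hfill$\square$

\head{\S 3. The sharp decay estimates of the solution to (1.1)}

For a function $\phi$ and an $\cS^+$-valued field $U$, define
\begin{align*}
\E[\phi](t)&=\sup_{s\le t}\|w\p\phi\|+\|w\si^{-\rho}\bar\p\phi\|_{2,2},\qquad\E[U](t)=\sup_{s\le t}\|wU\|+\|w\si^{-\rho}|U|_1\|_{2,2},\\
\cP[U](t)&=\sup_{s\le t}\|\tau^p|U|_1+\si^p|U|\|+\|\si^{-\rho}(\tau^p|U|_0+\si^p|U|_1)\|_{2,2}.
\end{align*}
Set $\E_k=1+\sum_{|I|\le k}(\E[h_I]+\E[U_I])$ and $\cP_k=1+\sum_{|I|\le k}\cP[U_I]$. In \S3--\S5 we assume that the solution exists on $[0,T]$, and that there
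\begin{equation}
\E_N(t)\le\Lambda\jt^\dl,\qquad\cP_k(t)\le\Lambda\jt^{\dl_k}\quad(0\le k\le N-1).\tag{3.1}
\end{equation}
The constant $\Lambda$ is large. We also put
$$\cA_k(t)=\sum_{|I|\le k}\|\tau^p\si^{-\rho}|U_I|_0\|+\jt^{-\rho}\cP_k(t),\qquad\text{so that}\quad\int_0^t\cA_k^2\,ds\les\cP_k(t)^2.$$
A dyadic decomposition in time shows that
\begin{equation}
\int_0^tf^2ds\les\jt^{2\dl'}\ \text{ for all }t\le T\quad\Longrightarrow\quad\int_0^T\js^{-\frac12-c}|f|\,ds\les1\ \text{ for each }c>\dl'.\tag{3.2}
\end{equation}

\st{Lemma 3.1.} {\it Let $|I|\le N-6$ and $j=|I|+3$. Then
\begin{equation}
|H_I|+\si|\p H_I|+\tau|\bar\p H_I|\les\jt^{2\dl}\tau^{-1},\qquad|H_I|_{LL}\les\tau^{-1}+\ka\tau^{-\ga/2}\les\ka.\tag{3.3}
\end{equation}
The form $Y=W_I$ satisfies
\begin{equation}
\tau\sC\les\cP_j\si^{-1-\ga}+\tau^{-1},\quad\tau\sB\les\cP_j\tau^{-p}\si^{-\frac12}+\tau^{-1},\quad\tau\sa\les\cA_j\tau^{-p}\si^{\frac\ga4}+\ka\tau^{-1}.\tag{3.4}
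\end{equation}
Moreover,
\begin{equation}
\sdb_I\les\tau^{-3/2},\qquad\sn_{|I|}\les\tau^{-7/3}\si^{-1}.\tag{3.5}
\end{equation}}

\noindent{\bf Proof.} Let $|J|\le N-3$. By (2.3) and (2.11),
$$|\p h_J|\les\jt^\dl\tau^{-1}\si^{-1/2}w^{-1},\qquad|W_J^+|\les\jt^\dl\tau^{-1}\si^{-1/2}.$$
Integration in $r$ from infinity gives $|h_J|\les\jt^\dl\tau^{-1}\si^{-\ga}$ for $q\ge0$, and $|h_J|\les\jt^\dl\tau^{-1}\si^{1/2}$ for $q<0$. In particular $\si\sd_J\les1$, and Lemmas 2.2 and 2.3 apply. By (2.4), (2.7) and (2.11), we also have $\|\sd_J\|\les\jt^\dl$ for $|J|\le N$. It follows from (2.13), (2.2) and (2.7) that $\|\square h_J\|_{L^1}\les\jt^{2\dl}$ for $|J|\le N-3$.

H\"ormander's inequality (see [15] and [17, \S10]) states that a function $\phi$ with zero Cauchy data satisfies
$$\tau|\phi(t,x)|\le C\sum_{|J|\le2}\int_0^t\!\!\int\frac{|Z^J\square\phi(s,y)|}{1+s+|y|}\,dy\,ds.$$
At $t=0$ we have $|h_J|+(1+r)|\p h_J|\les(1+r)^{-1-\ga}$. By Kirchhoff's formula, the free wave with these data is $O(\tau^{-1})$. Hence $|H_J|\les\jt^{2\dl}\tau^{-1}$ for $|J|\le N-5$, and (2.2) gives the first part of (3.3).

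By (2.6) and (2.7), $|\p_r(h_I)_{LL}|\les|\bar\p h_I|+\tau^{-2}1_{r\le\jt/2}$. This is $O(\tau^{-2+\dl}\si^{-\ga})$ for $q\ge1$ and $O(\tau^{-2+2\dl})$ for $q\le1$. Integrating from infinity, we get $|h_I|_{LL}\les\tau^{-1-\ga+\dl}+\si\tau^{-2+2\dl}$. This gives the second part of (3.3).

Now apply (2.3) to $W_I^+$, with the seminorms $|\cdot|$, $|\cdot|_1$ and $|\cdot|_0$. On the right side write $W_J^+=U_J+W_J^0$ and use (2.11). This bounds $\tau|W_I^+|$, $\tau|W_I^+|_1$ and $\tau|W_I^+|_0$ by the three right sides of (3.4). For $r<\jt/4$ we have $\ka\sim1$, and the first bound implies the other two. The terms $\ka|W_I^+|$, $|W_I^-|$ and $\ka\sB$ are covered by the same right sides, by (2.14), (3.3) and the term $\jt^{-\rho}\cP_j$ in $\cA_j$. Finally, (3.3) and (3.4) give $\sd_I\les\jt^{\dl'}\tau^{-1}\si^{-1}$ and $\sdb_I\les\tau^{-3/2}$, whence (3.5). \hfill$\square$

\st{Proposition 3.2.} {\it We have $\sS_\emptyset\les\tau^{-1}$. For $|I|\le n$ and $Y=W_I$,
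\begin{equation}
\sS_I\les\jt^\eta\tau^{-1},\qquad\tau\sC\les\jt^\eta\si^{-2\rho}+\tau^{-1},\qquad\tau\sm\les\jt^\eta\tau^{-1},\qquad\sd_I\les\jt^{2\dl}\tau^{-1}\si^{-1}.\tag{3.6}
\end{equation}}

\noindent{\bf Proof.} The last two bounds follow from the second one, by (2.14), (3.3) and (3.5). Let $\theta=\ga/10$ and $\mathcal R=\{\si\le t^\theta\}$. Outside $\mathcal R$ and on its boundary we have $\jt^{\dl'}\les\si^{\ga/2}$. There the first two bounds hold with $\eta=0$, by Lemma 3.1.

In $\mathcal R$ we have $t\ge1$, $r\sim t\sim\tau$ and $|H_J|_{LL}\les t^{-1}$ for $|J|\le N-6$. As in [10] and [17], we integrate along
$$L_*=L-\tfrac\ve4H_{LL}\Lb,\qquad L_*t\sim1,\qquad|L_*q|\les\ve t^{-1}.$$
Every backward integral curve starting in $\mathcal R$ reaches $\p\mathcal R$. Let $k=|I|\le n$.

We first treat $\zeta_I=\Pi\Lb(rH_I)$. From $r\square\phi=-L\Lb(r\phi)+r^{-1}\Delta_\omega\phi$, (2.1) and (3.3), we get $L_*\zeta_I=-r\Pi\wb H_I+O(t^{-4/3})$. The operator $\Lb=\p_t-\omega^i\p_i$ commutes with $\Pi$ and with $\omega$. So (2.13) and (3.5) yield
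$$|L_*\zeta_I|\les1_{k\ge1}\,\ve t^{-1}\sum_{|J|\le k}|\zeta_J|+t^{-4/3}.$$
By Gronwall's inequality, $|\zeta_\emptyset|\les1$ and $|\zeta_I|\les t^{C\ve}$. Together with (3.3), this bounds $\Pi\p H_I$.

Next let $\psi_I=rW_I^+(\Lb,\eb)$ and $\Psi_k=\sum_{|J|\le k}|\psi_J|$. By (3.4), $\sC(W_I)\les t^{-1}\Psi_k+t^{-3/2}$ and $\Psi_k\les t^{\dl'}$. Evaluate $d_AW_I=\J_I$ on $(L,\Lb,\eb)$, and use $\p_{\eb}L=\eb/r=-\p_{\eb}\Lb$. The angular derivative of $W_I(L,\Lb)$ is controlled by rotations, and we obtain
$$D_L\psi_I=rD_{\Lb}\big(W_I^-(L,\eb)\big)+r\J_I(L,\Lb,\eb)+O(t^{-3/2}).$$
Expand $W_I^-$ as in the proof of Lemma 2.3. By (2.9), (2.6) and (3.5),
$$rD_{\Lb}\big(W_I^-(L,\eb)\big)=\tfrac\ve4H_{LL}D_{\Lb}\psi_I+O\big(1_{k\ge1}\,\ve t^{-1}\Psi_k+t^{-4/3}\big).$$
We have $\J_\emptyset=0$. For $k\ge1$ we use the third bound in (2.16), whose factors have order at most $k-1$. By (3.4),
$$\tau^2\sB\sB\les t^{-1-\ga},\qquad\tau^2\sa\sC\les t^{\dl'}\big(t^{-p+\theta}\cA_{N-3}+t^{-2+\theta}\big).$$
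By (2.14) and (3.5), $\sm\les\ve(t^{-2}\Psi_{k-1}+t^{-7/3})$. Hence $\tau^2\sm\sC\les\ve t^{-1}\Psi_{k-1}^2+t^{-5/4}$. Altogether,
\begin{equation}
|D_{L_*}\psi_I|\les1_{k\ge1}\,\ve t^{-1}(\Psi_k+\Psi_{k-1}^2)+f(t),\qquad f(t)=t^{-1-\ga}+t^{-p+\theta+\dl'}\cA_{N-3}(t).\tag{3.7}
\end{equation}
Since $3\theta+2\dl'<\ga$, (3.2) gives $\int_1^Tt^{2\theta}f\,dt\les1$. In particular $\Psi_0\les1$.

The function $y_k=\si^{2\rho}\Psi_k$ is bounded on $\p\mathcal R$, and $\si^{2\rho}\le t^{2\theta}$ in $\mathcal R$. With $y_{-1}=0$, it follows that along each curve
$$y_k(t)\les1+\ve\int^t(y_k+y_{k-1}^2)\frac{ds}s.$$
By induction on $k$, $y_k\les t^{C\ve}$. It remains to take $C\ve\le\eta$. \hfill$\square$

\head{\S 4. Weighted energy estimates for the problem (1.1)}

If $*_gV=-iV$, let $\T$ be the stress tensor of ${\rm Re}\,V$, as on the right side of (1.1). It is trace free. The inner product on $\mathfrak k$ is invariant, so the divergence formula for Maxwell fields with electric and magnetic sources remains valid. It gives
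\begin{equation}
|X^\nu\nabla^\mu\T_{\mu\nu}|\les|\langle\iota_X\bar V\wedge d_AV\rangle|.\tag{4.1}
\end{equation}
We use (4.1) both for $g$ and for $m$. The fields below are assumed to have finite energies.

\st{Proposition 4.1.} {\it Let $U$ be $\cS^+$-valued and $f=d_A(U+\B U)$. Then
\begin{align}
\E[\phi](t)&\les\E[\phi](0)+\ve\int_0^t\js^{-1}\E[\phi]\,ds+\|w\wb\phi\|_{\LL},\tag{4.2}\\
\E[U](t)&\les\E[U](0)+\ve\int_0^t\js^{-1}\E[U]\,ds+\|w|f|_\flat\|_{\LL}+\|wf\|_{\GG}.\tag{4.3}
\end{align}}

\noindent{\bf Proof.} Let $P^\mu=\fg^{\mu\nu}\p_\nu\phi\,\p_t\phi-\frac12\dl^\mu_0\fg^{\alpha\beta}\p_\alpha\phi\,\p_\beta\phi$, so that $-P^0\sim|\p\phi|^2$. In wave coordinates,
$$\p_\mu(w^2P^\mu)=w^2\p_t\phi\,\wb\phi-\tfrac\ve2w^2\p_tH^{\mu\nu}\p_\mu\phi\,\p_\nu\phi+2ww'L_\mu P^\mu.$$
By (2.1), (2.6) and (3.3),
\begin{align*}
|\p_tH^{\mu\nu}\p_\mu\phi\,\p_\nu\phi|&\les|\p H|_{LL}|\p\phi|^2+|\p H||\bar\p\phi||\p\phi|\les\tau^{-1}|\p\phi|^2+\si^{-2}|\bar\p\phi|^2,\\
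L_\mu P^\mu&\ge c|\bar\p\phi|^2-C\ve(|H|_{LL}+|H|^2)|\p\phi|^2\ge c|\bar\p\phi|^2-C\ve\ka|\p\phi|^2.
\end{align*}
We integrate and use $w\si^{-2\rho}\le w'\les w\si^{-1}$. The term $\ve\si^{-2}|\bar\p\phi|^2$ is absorbed by the positive bulk. Dividing by the nondecreasing function $\E[\phi](t)$ gives (4.2).

For $V=U+\B U$ we have
$$\nabla^\mu(w^2\T_{\mu0})=w^2\nabla^\mu\T_{\mu0}+\tfrac12w^2\T^{\mu\nu}\p_tg_{\mu\nu}+2ww'\T(\nabla q,\p_t),\qquad\T(-\nabla t,\p_t)\sim|U|^2.$$
Write ${\rm Re}\,V=dq\wedge\xi+O(|V|_1)$, and note that $|V|_1\les|U|_1+\ve|H||U|$. The tensor $\T$ is a multiple of $L\otimes L$ of size $|\xi|^2$, up to $O(|U||U|_1+|H||U|^2)$. So
$$|\T^{\mu\nu}\p_tg_{\mu\nu}|\les\ve\big(\tau^{-1}|U|^2+\si^{-2}|U|_1^2\big)$$
as above. For $H=0$ we have $\T(\nabla q,\p_t)\sim|U|_1^2$. For the form $dq\wedge\xi$ itself, $\T(\nabla q,\p_t)$ is a constant multiple of $g(dq,dq)g(\xi,\xi)-|g(dq,\xi)|^2$, which is $O(\ve(|H|_{LL}+|H|^2)|\xi|^2)$. The remaining terms containing $H$ are $O(\ve|H||V||V|_1)$. Therefore
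\begin{equation}
\T(\nabla q,\p_t)\ge c|U|_1^2-C\ve\ka|U|^2.\tag{4.4}
\end{equation}
By (4.1), $|\nabla^\mu\T_{\mu0}|\les|U||f|_\flat+|V|_1|f|$. Since $\sup_x|H|$ is square integrable in time, $\|w\si^{-\rho}|V|_1\|_{2,2}\les\E[U]$. Integration gives (4.3). \hfill$\square$

\st{Proposition 4.2.} {\it Let $U$ be $\cS^+$-valued. Then $\cP[U](t)\les\cP[U](0)+[\![d_AU]\!]$, where
\begin{equation}
[\![f]\!]=\|\si^p|f|_\flat\|_{\LL}+\|\si^pf\|_{\GG}+\|\tau^pf(L,\e,\eb)\|_{\LL}+\|\tau^pf(L,\Lb,\e)\|_{\GG}.\tag{4.5}
\end{equation}}

\noindent{\bf Proof.} We work with the flat metric. Let $y(s)=|s|^{2p}$ and
$$X=e^{\varphi(q)}X_0,\qquad X_0=(1+y(t+r))L+(1+y(t-r))\Lb.$$
Since $\T$ is trace free,
$$\T^{\mu\nu}\p_\mu(X_0)_\nu=\Big(\frac{y(t+r)-y(t-r)}r-y'(t+r)-y'(t-r)\Big)\T(L,\Lb).$$
As in [20], this is nonnegative. For $t\ge r$, use the concavity of $y'$ on $[0,\infty)$. For $t<r$, put $z=(r-t)/(r+t)$. The claim becomes $1-z^{2p}\ge p(1+z)(1-z^{2p-1})$, which holds because $p\le1$ and $z\le z^{2p-1}$.

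The derivative of $e^\varphi$ contributes $\si^{-2\rho}\T(L,X)$. By (2.8),
$$\T(\p_t,X)\sim\tau^{2p}|U|_1^2+\si^{2p}|U|^2,\qquad\T(L,X)\sim\tau^{2p}|U|_0^2+\si^{2p}|U|_1^2.$$
Also by (2.8), the one-form $\iota_L\bar U$ vanishes on $L$ and on $\e$. So for $f=d_AU$, the right side of (4.1) is bounded by a multiple of
$$\tau^{2p}\big(|U|_0|f(L,\Lb,\e)|+|U|_1|f(L,\e,\eb)|\big)+\si^{2p}\big(|U||f|_\flat+|U|_1|f|\big).$$
The integral of this expression is $O(\cP[U]\,[\![f]\!])$, which proves the proposition. \hfill$\square$

\vskip 0.2cm
We now estimate the sources produced by the Coulomb field. The first term of $d_AW_I^0$ in (2.12) is supported in $|q|\le1$ and is $O(\tau^{-2})$. It vanishes on $(L,\e,\eb)$, and by (2.11) its seminorm $|\cdot|_\flat$ is $O(\tau^{-3})$. Hence it contributes $O(1)$ to (4.3) and to (4.5). Next, by (2.12) and (3.3),
$$|d_A(\B W_I^0)|\les\tau^{-5/2}\si^{-1}+\ve|H|\tau^{-2}\chi(q)|\Theta|.$$
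A direct integration gives
\begin{equation}
\|w\tau^{-5/2}\si^{-1}\|\les\jt^{-5/4}.\tag{4.6}
\end{equation}
Only the terms containing $\Theta$ remain. Gronwall's inequality alone would bound them by a large power of $t$, depending on $|Q|$. We avoid this by adding a factor to the weight.

\st{Proposition 4.3.} {\it We have $\|\tau^{p-2}\chi(q)\Theta\|\les\jt^{\eta-1}$. Consequently, for $|I|\le N$, the form $d_A(W_I^0+\B W_I^0)$ contributes $O(\jt^\eta)$ to the right side of (4.3), and $[\![d_AW_I^0]\!]\les\jt^\eta$.}

\noindent{\bf Proof.} Let $U=U_\emptyset$, so that $d_A(U+\B U)=-d_A(W^0+\B W^0)$. Since $A_0=0$ and $[Q,Q]=0$,
\begin{equation}
\p_t\Theta_i=[F_{0i},Q],\qquad|\p_t\Theta|\le C_1|Q||U|+O(\tau^{-3+2\dl}).\tag{4.7}
\end{equation}
In this proof, $c$ and $C_1$ denote constants independent of a parameter $\ell\ge1$ to be chosen. Repeat the proof of (4.3) with $w^2$ replaced by
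$$\tilde w^2=w^2e^{\ell v},\qquad v=\frac{q_+}{1+r}\in[0,1].$$
For $q>0$ we have $dv=(1+r)^{-2}(\jt\,dq-q\,dt)$. By (4.4), the new factor adds $c\ell\,\mathcal I$ to the left side of the energy identity, where
$$\mathcal I=\int_0^t\!\!\int_{q>0}\tilde w^2\frac q{(1+r)^2}|U|^2dx\,ds.$$
It also adds an error of size $\ell\ve\tau^{-1}\tilde w^2|U|^2$, which is of the type already present.

The terms containing $\Theta$ contribute at most
$$\mathcal I'=C_1\int_0^t\!\!\int_{q\ge1/4}\tilde w^2r^{-2}|U||\Theta|\,dx\,ds.$$
In this region $-\p_t\tilde w^2\ge\tilde w^2/\si$. For fixed $x$, integration by parts over $0\le s\le\min(t,r-\frac14)$ gives
$$\int\tilde w^2\si^{-1}|\Theta|^2ds\le2(\tilde w^2|\Theta|^2)|_{s=0}+4\int\tilde w^2\si|\p_t\Theta|^2ds.$$
Multiply by $r^{-2}$ and integrate in $x$. The initial term is bounded because $\|\bar A\|_{0,p-1}\les1$, and the last term of (4.7) gives a convergent integral. By the Cauchy--Schwarz inequality,
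$$\mathcal I'\le C_1(1+|Q|^2)\,\mathcal I+C_\ell.$$
Fix $\ell$ so large that $c\ell\,\mathcal I$ absorbs the first term. Since $\tilde w\sim w$, we obtain $\E[U]\les1+\ve\int_0^t\js^{-1}\E[U]\,ds$. Hence $\E[U]\les\jt^\eta$, and by (4.7) also $\|w\p_t\Theta\|\les\jt^\eta$.

If $r\ge t+\frac14$ and $s\le t$, then $w(r-s)\ge(1+t-s)^p$. Therefore
$$\|\tau^{p-2}\chi(q)\Theta(t)\|\les\jt^{-1}\|\bar A\|_{0,p-1}+\jt^{p-2}\int_0^t(1+t-s)^{-p}\js^\eta ds\les\jt^{\eta-1}.$$
The last assertion follows, since $w+\si^p\les\tau^p$. \hfill$\square$

\head{\S 5. Higher order energy estimates for the problem (1.1)}

We first estimate the products which appear in Lemma 2.3.

\st{Lemma 5.1.} {\it For $|I|,k\le N$, $\eta'\in\{0,\eta\}$ and $0\le a\le1$,
\begin{align}
&\|\js^\eta w\sn_k\|_{\LL}+\Big\|w{\sum}'\sd_J\sd_K\Big\|_{\GG}\les1,\qquad\|\js^{\eta'}w\sL_k\|_{\LL}\les1+\int_0^t\js^{\eta'-1}\E_k\,ds,\tag{5.1}\\
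&\|\tau^aW_I^-\|\les\jt^{a-1+3\dl}.\tag{5.2}
\end{align}}

\noindent{\bf Proof.} Put $\sd^1=\sum_{|J|\le k}(|\p h_J|+\si^{-1}|h_J|+|U_J|)$ and $\sdb^1=\sum_{|J|\le k}(|\bar\p h_J|+|U_J|_1)+\ka\sd^1$. By (2.4), (2.7) and (2.11), for $|J|\le k$,
$$\sd_J\les\sd^1+\tau^{-1}\si^{-1},\qquad\sdb_J\les\sdb^1+\tau^{-2},\qquad\|w\sd^1\|+\|w\si^{-\rho}\sdb^1\|_{2,2}\les\E_k.$$
Bounding the factors of order at most $n$ by (3.5) and (3.6), we get
\begin{align*}
\sn_k&\les\tau^{-3/2}\sd^1+\jt^{2\dl-1}\si^{-1}\sdb^1+\tau^{-5/2}\si^{-1},\\
\si^\rho{\sum}'\sd_J\sd_K&\les\jt^{2\dl-1}\big(\sd^1+\tau^{-1}\si^{\rho-2}\big).
\end{align*}
The first bound in (5.1) follows from (3.2), (4.6) and $\|w\tau^{-1}\si^{\rho-2}\|\les1$. Similarly, (2.14) gives $|W_I^-|\les\jt^{2\dl}\tau^{-1}\sum_{|J|\le N}\sd_J$, which implies (5.2).

Consider a term of $\sL_k$. The parts $\p H_K^0$ and $W_K^0$ give $O(\tau^{-2}\sd_J)$, which is estimated like $\sn_k$. The rest is $O(\tau^{-1}\sd^1)$ if $|J|\le n$, by (3.3). The same is true for the part $H_J^0$ of $H_J$ at any order. We are left with
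$$\jt^{2\dl}\tau^{-1}\si^{-2}|h_J|_{LL},\qquad|J|\le k.$$
For $r\le\jt/2$ this is $O(\tau^{-3/2}\sd^1)$. For $r\ge\jt/2$ we have $|\p_r(h_J)_{LL}|\les|\bar\p h_J|$ by (2.7). Let $b(t)=\|w\si^{-\rho}\bar\p h_J\|$. Integrating from infinity,
$$\int_{\mathbb S^2}|h_J|_{LL}^2d\omega\les b^2\int_r^\infty\frac{\si^{2\rho}}{w^2r'^2}dr'\les b^2\big(\jt^{-1-3\ga/2}+1_{q<0}\,\si^{1+2\rho}\jt^{-2}\big).$$
The functions $w^2\si^{-4}$ and $\si^{2\rho-3}$ are integrable in $q$. So the norm of $w\tau^{-1}\si^{-2}|h_J|_{LL}$ in $L^2(r\ge\jt/2)$ is $O(\jt^{-1/2-3\ga/4}b)$. By (3.2), this term contributes $O(1)$. \hfill$\square$

\vskip 0.2cm
The next lemma handles the large Yang--Mills self-interaction. Its right sides carry no small factor, but they involve only quantities of lower order.

\st{Lemma 5.2.} {\it Let $1\le|I|\le k\le N$. Then
\begin{equation}
\|w|\J_I|_\flat\|_{\LL}+\|w\J_I\|_{\GG}\les1+\int_0^t\js^{\eta-1}\E_{k-1}\,ds,\qquad[\![\J_I]\!]\les\jt^{2\dl_{k-1}}.\tag{5.3}
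\end{equation}}

\noindent{\bf Proof.} In Lemma 2.4 write each factor as $W^0+W^1$. The bracket of two Coulomb factors vanishes. In each remaining monomial of (2.16) we estimate one factor $Y$ pointwise and the other factor $Y'=W_K^1$, $|K|\le k-1$, in $L^2$. Quantities evaluated on $Y'$ carry a prime. We choose $Y$ by the following rule.

A Coulomb factor is always taken as $Y$. Otherwise, in the monomials $\sa\sC$ and $\sm\sB$, we take the factor carrying $\sC$ or $\sm$, respectively, whenever its order is at most $n$. In all other cases we take a factor of lowest order.

If $Y=W_J^1$, then $|J|\le n$. With $j=|J|+3$, (2.11), (3.4) and (3.6) give
\begin{equation}
\begin{aligned}
&\tau\sa\les\cA_j\tau^{-p}\si^{\ga/4}+\ka\tau^{-1},&&\tau\sB\les\cP_j\tau^{-p}\si^{-1/2}+\tau^{-1},\\
&\tau\sC\les\jt^\eta\si^{-2\rho}+\tau^{-1},\qquad&&\tau\sm\les\jt^\eta\tau^{-1}.
\end{aligned}\tag{5.4}
\end{equation}
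We call the first terms in the bounds for $\sa,\sB,\sC$ the leading terms. For a Coulomb factor, (5.4) holds without them. For $Y'$, (3.1) and (5.2) give
\begin{equation}
\begin{aligned}
&\|\si^p\sC'\|+\|\tau^p\sB'\|+\|\tau^p\si^{-\rho}\sa'\|_{2,2}\les\jt^{\dl_{k-1}},\\
&\|w\sC'\|\les\E_{k-1},\qquad\|\sm'\|\les\jt^{3\dl-1}.
\end{aligned}\tag{5.5}
\end{equation}

{\bf Case 1. The terms of (5.4) which are not leading.} They contribute $O(\jt^\eta\tau^{-1}\sC')$ to $|\J_I|$. Since $\ka\sC'\les\sB'$, they contribute $O(\jt^\eta\tau^{-1}\sB')$ to the components $(L,\Lb,\e)$ and $(L,\e,\eb)$. We measure them in $\LL$. By (5.5), they give $\int_0^t\js^{\eta-1}\E_{k-1}ds$ in the first estimate of (5.3), and $\jt^{\eta+\dl_{k-1}}$ in the second.

In the other two cases, $\sa,\sB,\sC$ stand for their leading terms.

{\bf Case 2. The terms which gain a power of $t$.} Since $\jt\le\tau$ and $\si\le\tau$,
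\begin{equation}
\begin{aligned}
&{\rm(i)}\ \ \tau\sa\les\jt^{-\rho}\cA_j,&&{\rm(ii)}\ \ \si^{p+\rho}\tau\sC\les\jt^{\eta-\rho}\tau^p,\\
&{\rm(iii)}\ \ \si^\rho\tau\sB\les\jt^{\dl'-\rho},\qquad&&{\rm(iv)}\ \ \si^p\tau\sB\les\jt^{\dl'-1-\ga}\tau^p.
\end{aligned}\tag{5.6}
\end{equation}
We apply these bounds as follows.
\begin{itemize}
\item In $\|\si^p|\J_I|_\flat\|_{\LL}$, use (i) for $\sa\sC'$, (ii) for $\sC\sa'$, and (iv) for $\sB\sB'$.
\item In $\|\si^p\J_I\|_{\GG}$, use (iii) for $\sB\sC'$ and (ii) for $\sC\sB'$.
\item In $\|\tau^p\J_I(L,\e,\eb)\|_{\LL}$, use (i) for $\sa\sB'$ and (iii) for $\sB\sa'$.
\item In $\|\tau^p\J_I(L,\Lb,\e)\|_{\GG}$, use (iii) for $\sB\sB'$.
\end{itemize}
In the two $\GG$ norms, the terms are placed in $\|\si^\rho\cdot\|_{2,2}$. Each contribution is $O(1)$ by (5.5) and (3.2), because $2\dl'<\rho-\frac12$. As $w\les\si^p$, the first two items also apply to the first estimate of (5.3).

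{\bf Case 3. The four remaining terms.} Consider $\sC\sm'$ in $|\J_I|_\flat$. By (2.14), $\tau\sC\sm'\les\jt^\eta(\sn_{k-1}+\sL_{k-1})$. By (5.1), this completes the proof of the first estimate of (5.3). Also $\si^p\tau\sC\sm'\les\jt^\eta\sm'$, which contributes $\jt^{4\dl}$ to the second.

For $\sC\sa'$ in $\J_I(L,\Lb,\e)$, we have $\si^\rho\tau^{p+1}\sC\sa'\les\jt^\eta\tau^p\si^{-\rho}\sa'$. This contributes $\jt^{\eta+\dl_{k-1}}$.

Finally, consider $\sa\sC'$ in $\J_I(L,\Lb,\e)$ and $\sB\sm'$ in $\J_I(L,\e,\eb)$. By our rule, they occur only when $|K|>n$. Then $j=|J|+3\le k-1$, and
$$\|\si^\rho\tau^{p+1}\sa\sC'\|_{2,2}\les\|\cA_{k-1}\si^p\sC'\|_{2,2}\les\jt^{2\dl_{k-1}},$$
$$\|\tau^{p+1}\sB\sm'\|_{\LL}\les\|\cP_{k-1}\sm'\|_{\LL}\les\jt^{\dl_{k-1}+3\dl}.$$
Since $\dl_{k-1}\ge5\dl$, the second estimate of (5.3) follows. \hfill$\square$

\st{Proposition 5.3.} {\it There is a constant $C_*$, depending on $\Lambda$ but not on $T$ or $\ve$, such that for small $\ve$ and $t\le T$,
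\begin{equation}
\E_N(t)\le C_*\jt^{\dl/2},\qquad\cP_k(t)\le C_*\jt^{\dl_k-\dl/2}\quad(0\le k\le N-1).\tag{5.7}
\end{equation}}

\noindent{\bf Proof.} Let $|I|\le k\le N$. We apply (4.2) to $h_I$, with $\wb h_I=\wb H_I-\wb H_I^0$. By (2.7) and (3.3), $\|w\wb H_I^0\|_{\LL}\les1$. The terms $\ve\sn_k$ and $\ve\sL_k$ in (2.13) are estimated by (5.1).

In $\ve\sS_J\sS_K$ we may assume $|J|\le|K|$. The parts $H_K^0$ and $W_K^0$ give $O(\tau^{-2}\sd_J)$, which is covered by (3.6) and (4.6). By Proposition 3.2, the rest has weighted norm $O(\ve\jt^{-1}\E_k)$ if $J=\emptyset$, and $O(\jt^{\eta-1}\E_{k-1})$ otherwise.

Next we apply (4.3) to $U_I$. By (2.10) and the definition of $R_I$,
$$d_A(U_I+\B U_I)=\J_I-d_A(W_I^0+\B W_I^0)-d_AR_I.$$
The three terms are estimated by Lemma 5.2, by Proposition 4.3, and by (2.15) with (5.1). With $\E_{-1}=0$, we conclude that
$$\E_k(t)\les\jt^\eta+\ve\int_0^t\js^{-1}\E_k\,ds+\int_0^t\js^{\eta-1}\E_{k-1}\,ds.$$
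For small $\ve$, Gronwall's inequality and induction give $\E_k\les\jt^{(k+1)\eta}$. This proves the first bound in (5.7).

Now let $|I|\le k\le N-1$, and apply Proposition 4.2 to
$$d_AU_I=\J_I-d_AW_I^0-d_AW_I^-.$$
Since $D_{\Lb}W_I^-$ takes values in $\cS^-$, it vanishes on $(L,\e)$. Hence the components $(L,\Lb,\e)$ and $(L,\e,\eb)$ of $d_AW_I^-$ contain only the tangential derivatives $\bar D$. By (2.2), $p\le1$ and (5.2),
$$[\![d_AW_I^-]\!]\les\big\|\si^p|DW_I^-|+\tau^p|\bar DW_I^-|\big\|_{\LL}\les\sum_{|J|\le N}\|W_J^-\|_{\LL}\les\jt^{3\dl}.$$
Together with Proposition 4.3 and Lemma 5.2, this yields $\cP_0\les\jt^{3\dl}$ and $\cP_k\les\jt^{2\dl_{k-1}}$ for $k\ge1$. Both exponents are smaller than $\dl_k-\dl/2$. \hfill$\square$

\head{\S 6. The proof of Theorem 1.1}

We need the theorem of Eardley and Moncrief [12] in the following form. Smooth data on $\R^3$ which satisfy the Gauss constraint and belong to all Sobolev spaces $H^s$ give a global smooth Yang--Mills field on Minkowski space. This field is unique in the temporal gauge. The proof of the next lemma uses conformal inversion, as in [7] and, for charged fields, [26].

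\st{Lemma 6.1.} {\it For the flat solution with data $(A^*,E^*)$, the quantities $\E_N$ and $\cP_{N-1}$, computed with $H=0$ and $Q=Q^*$, are bounded on $[0,\infty)$.}

\noindent{\bf Proof.} By finite speed of propagation, $A=Q^*tr^{-2}dr$ for $t\ge0$ and $q\ge R_0$. So $U_I=0$ in this region.

Let $t'=t+R_0+1$, and consider the conformal map $(y^0,y)=(t',x)/(t'^2-r^2)$. It sends the hyperboloid $t'^2-r^2=t'$, $t'\ge1$, to the ball $\{y^0=1,\ |y|<1\}$. It sends the region $\{t\ge0,\ q\le R_0\}$ into the past domain of dependence of this ball. Along the hyperboloid, $q\to R_0+\frac12$ as $r\to\infty$.

The inversion preserves the Coulomb field up to sign. Hence, after a gauge transformation, the transformed data near $|y|=1$ have zero connection and electric field $\pm Q^*y/|y|^3$. We extend them to $|y|\ge1$ by this formula. By [12], the transformed field extends smoothly to the compact closure of the domain of dependence.

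The fields $Z$ are polynomial in $(y^0,y)$. So every $W_I$ is bounded in these coordinates. The images of $L$, $e_a$ and $\Lb$ have lengths $O(\tau^{-2})$, $O(\tau^{-1}\si^{-1})$ and $O(\si^{-2})$. For $q\le R_0$ it follows that
$$|W_I|_0\les\tau^{-3}\si^{-1},\qquad|W_I|_1\les\tau^{-2}\si^{-2},\qquad|W_I|\les\tau^{-1}\si^{-3}.$$
By (2.11), $W_I^0$ satisfies the same bounds there. Since $p\le\frac34$, integration shows that $\cP[U_I]$ is bounded. Finally, $\E[U_I]\les\cP[U_I]$. \hfill$\square$

\vskip 0.2cm
We recall the standard local theory (see [6], and [19] for the weighted setting). In our gauges, (1.1) reduces to a quasilinear symmetric hyperbolic system for $(\fg,\p\fg,A,F)$. The constraints and the gauge conditions propagate. A smooth solution can be continued as long as $\fg-m$ stays small and $(\p\fg,A,F)$ stays bounded in $C^1$. On bounded time intervals, the energy method with polynomial weights applies to
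$$\ve h,\qquad A-\chi(q)Qtr^{-2}dr,\qquad F-\chi(q)Qr^{-2}dt\wedge dr.$$
The sources produced by the subtracted terms are compactly supported or $O(r^{-4})$, so they belong to the weighted spaces in (1.4). Thus $\E_N$ and $\cP_{N-1}$ are finite and continuous in $t$.

The same method gives Cauchy stability, for which (1.4) provides one spare derivative. Namely, fix $T_0$. For small $\ve$ the solution exists on $[0,T_0]$. There $\ve h=O(\ve^2)$ in the weighted norms, because its data and $\lambda$ have this size. As $\ve\to0$, the quantities $\E_N(T_0)$ and $\cP_{N-1}(T_0)$ tend to their values for the flat solution, uniformly for data satisfying (1.4).

We choose the constants in the following order. First take $\Lambda$ so that the quantities in Lemma 6.1 are at most $\Lambda/4$. Let $C_*$ be given by Proposition 5.3. Next take $T_0$ so that $C_*(1+T_0)^{-\dl/2}\le\Lambda/2$. Finally take $\ve_0$ so small that \S3--\S5 apply and that
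$$\E_N(T_0)\le\Lambda/2,\qquad\cP_{N-1}(T_0)\le\Lambda/2.$$

Suppose that (3.1) holds on $[0,T]$. Then it holds with $\Lambda/2$ in place of $\Lambda$. For $t\le T_0$ this follows from the last display, and for $t\ge T_0$ it follows from (5.7). By continuity, (3.1) holds on the whole interval of existence.

By Lemma 3.1, $\fg-m$ is small, and $\p H$, $\p^2H$, $F$ and $DF$ are bounded. Since $\p_tA_i=F_{0i}$, the quantities $A$, $\p F$ and $\p A$ are in turn bounded on bounded time intervals. Hence the solution exists for all $t\ge0$. The estimates (1.5) follow from (3.3) and Proposition 3.2. Reversing time gives the solution for $t\le0$.

It remains to prove completeness. Parametrize a future directed causal geodesic by $t$, and let $v$ be its velocity, with $v^0=1$. Let $s$ be an affine parameter, and put $\mathsf E=-g(\p_t,v)\,dt/ds\sim dt/ds$. The geodesic equation gives $|\frac d{dt}\log\mathsf E|\les|\p_tg(v,v)|$. By (2.6) and (3.3),
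$$|\p_tg(v,v)|\les|\p H|_{LL}+|\p H|(|v-L|+|H|)\les\tau^{-5/4}+\jt^{-1/2}\si^{-2}|v-L|^2.$$
Since $v$ is causal, $|v-L|^2\le-2\,dq/dt+C|H|$. The function $\jt^{-1/2}|H|$ is integrable along the geodesic. Also $\si^{-2}$ has a bounded primitive in $q$, so integration by parts shows that $\int\jt^{-1/2}\si^{-2}(dq/dt)\,dt$ is bounded. Thus $\mathsf E$ is bounded above and below. The geodesic therefore exists for all $t$, and $s\to\infty$ as $t\to\infty$. The same argument applies to the past. This completes the proof of Theorem 1.1. \hfill$\square$

\end{document}
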